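\documentclass[english,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Typical conservative $C^{1+\alpha}$ diffeomorphisms]{Typical conservative $C^{1+\alpha}$ diffeomorphisms are weakly mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d\ge2$ there is an $\alpha_0>0$ with the following property. On a closed connected $d$-manifold, for $\alpha<\alpha_0$, weak mixing is typical in the $C^{1+\alpha}$ closure of the smooth volume preserving diffeomorphisms. The same is true for symplectic diffeomorphisms. Thus the Oxtoby--Ulam theorem remains valid beyond the $C^1$ topology, with no hypothesis of hyperbolicity. In particular, the volume is the only pseudo-physical measure of a typical map.
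\end{abstract}
\maketitle

\section{Introduction}

Which invariant measures describe a randomly chosen orbit of a typical map? In the $C^0$ topology the answer depends on whether volume is preserved. Without that constraint, Abdenur and Andersson \cite{AA} found that there is no physical measure. Catsigeras and Troubetzkoy \cite{CT} then showed that, on the interval, the pseudo-physical measures fill the closure of the set of ergodic measures. With that constraint, the typical homeomorphism is ergodic, by the theorem of Oxtoby and Ulam \cite{OU}, and even weakly mixing \cite{KS}. In high regularity this is false, since KAM theory gives open sets of non-ergodic maps. The problem is to find how much smoothness typical ergodicity can bear.

In the conservative $C^1$ topology transitivity is typical \cite{BC,ABC}. Ergodicity is typical among maps of positive metric entropy, by work of Avila, Crovisier and Wilkinson \cite{ACW1,ACW2}, see also \cite{ABW}. The general $C^1$ case is recorded as open in \cite{ACW1}. For Sobolev topologies see \cite{AABT}. The perturbation methods of the $C^1$ theory depend on the invariance of the $C^1$ norm under rescaling, which H\"older norms of the derivative do not share. In this article we prove that ergodicity is nevertheless typical in the $C^{1+\alpha}$ topology for small $\alpha>0$.

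\subsection{Definitions}
Let $M$ be a closed connected manifold of dimension $d\ge2$, and $m$ a smooth probability volume on $M$. We fix a Riemannian metric with volume $m$. Two settings are treated together. In the first, \emph{conservative} means preserving $m$. In the second, $m$ is the normalized volume of a symplectic form, and conservative means preserving this form.

\begin{definition}
For $0\le\alpha<1$, let $\D^\alpha$ be the closure of the set of conservative $C^\infty$ diffeomorphisms in $\mathrm{Diff}^{1+\alpha}(M)$. It is a Baire space. A property is \emph{typical} in $\D^\alpha$ if it holds on a dense $G_\delta$ subset.
\end{definition}

A conservative map is \emph{weakly mixing} if it has no non-constant eigenfunction in $L^2(m)$. Such a map is ergodic.

\begin{definition}[\cite{CE,CT}]
Let $p\omega(x)$ be the set of weak$^*$ limit points of $\frac1n\sum_{j<n}\delta_{f^jx}$. A probability measure is \emph{pseudo-physical} for $f$ if each of its neighborhoods meets $p\omega(x)$ for a set of points $x$ of positive volume.
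\end{definition}

\subsection{Statement of results}
There is an $\alpha_0>0$, depending only on $d$, such that the following hold in both settings for $0\le\alpha<\alpha_0$.

\noindent$\bullet$ A typical map in $\D^\alpha$ is weakly mixing. In particular every smooth conservative diffeomorphism is a $C^{1+\alpha}$ limit of ergodic ones (Theorem \ref{main}).

\noindent$\bullet$ A typical map in $\D^\alpha$ has exactly one pseudo-physical measure, namely $m$, and almost every orbit is equidistributed (Corollary \ref{pseudo}).

\noindent$\bullet$ The case $\alpha=0$ answers the question of \cite{ACW1}: a generic conservative $C^1$ diffeomorphism is weakly mixing (Corollary \ref{Cone}).

The value of $\alpha_0$ given by the proof is very small. For $\alpha>0$ we make no claim about $C^{1+\alpha}$ maps outside the closure of the smooth ones.

The proof uses a random smooth perturbation with two distinguished scales $\rho\ll s$. At scale $\rho$, an orbit does not meet the same part of the perturbation twice for a long time, so this part acts like independent noise (Section \ref{sreturns}). The perturbation at scale $s$ amplifies the noise until it fills a volume close to $s^d$ (Section \ref{sspread}). An almost invariant set is then determined by little information, too little for its boundary to fit the many independent perturbations that it meets (Section \ref{sboundary}). The main difficulty is that the exceptional orbits must occupy a volume much smaller than $s$, since otherwise they could contain that boundary.

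Several ideas come from elsewhere. Random perturbations were used to prove generic statements by Bochi \cite{B}. Kaloshin and Hunt \cite{KH} estimate close returns under random perturbations by passing to shorter almost periodic loops. The use of the two-point motion to show that stirring amplifies a small noise appears in \cite{BBP}. Section \ref{sspread} also uses the dilation proof of Hardy's inequality and a disjoint occurrence argument in the style of \cite{BK}. Section \ref{sboundary} combines Maurey's sampling method with Peierls' counting of contours. Lemma \ref{heavy} imitates the superharmonicity of Riesz kernels for stable processes.

\section{Four technical lemmas}

The letter $C$ denotes constants. \emph{Constants appearing in exponents depend only on $d$.} In this section $L$ is a large number. A conservative diffeomorphism $G$ is \emph{$(L,\beta)$-bounded} if the norms and the $\beta$-H\"older constants of $DG^{\pm1}$ are at most $L$.

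A \emph{path} is a sequence of points $(x_t)_{t\in I}$, where $I$ is a finite interval of integers. It is a \emph{$\delta$-path} for $G$ if $\dist(Gx_{t-1},x_t)\le\delta$ at each step. It is \emph{$L$-tame} for $G$ if it has at most $L$ steps and $\|DG^{t'-t}(x_t)\|\le L$ for all $t,t'\in I$. It is an \emph{$r$-loop} if it has at least one step and its endpoints are within distance $r$. It is \emph{$r$-separated} if no subpath is an $r$-loop.

\begin{lemma}\label{shadow}
There is a $C_1=C_1(d)\ge2$ with the following property. Let $G$ be $(L,\beta)$-bounded, let $I\ni0$ have length at most $L$, and suppose $\|DG^t(x)\|\le L$ for $t\in I$. Let $\delta\le L^{-2C_1/\beta}$, let $(x_t)_{t\in I}$ be a $\delta$-path with $\dist(x_0,x)\le\delta$, and let $G'$ be $\delta$-close to $G$ in $C^1$. Then, in charts along the orbit of $x$,
$$\dist(x_t,G^tx)\le L^{C_1}\delta,\qquad \|DG'^{\,t'-t}(x_t)-DG^{t'-t}(G^tx)\|\le L^{C_1}\delta^\beta$$
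for $t,t'\in I$. In particular the path is $2L^d$-tame for $G'$.
\end{lemma}

\begin{proof}
The matrices $A_t=DG(G^tx)$ have determinant $\pm1$. So all products of consecutive $A_t$, and their inverses, have norm at most $L^d$. If each factor is changed by at most $\eta\le L^{-d-2}$, expanding shows that such a product changes by at most $2L^{2d+1}\eta$. As long as the differences $z_t=x_t-G^tx$ are at most $L^{d+3}\delta$, they satisfy $z_{t+1}=(A_t+E_t)z_t+O(\delta)$ with $\|E_t\|\le L^{d+5}\delta^\beta$. Solving this recursion, forwards and backwards, gives $|z_t|\le CL^{d+2}\delta$. The first inequality follows by induction. The same argument applies to the $G'$-orbit of each $x_t$, and comparing products gives the second inequality.
\end{proof}

Fix $r<R$ and $\Theta>1$. A \emph{band} is an interval $[u,\Theta u]$. A path is \emph{$(r,R,\Theta)$-lacunary} if, for every $r'\in[r,R]$ and every subpath which is an $r'$-loop, those distances between points of the subpath that lie in $(r',R]$ can be covered by $d+1$ bands.

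\begin{lemma}\label{lacunary}
There is a $C_2=C_2(d)$ such that, if $G$ is $(L,\beta)$-bounded, $\Theta=L^{C_2}$ and $r<R=L^{-C_2/\beta}$, then every $L$-tame $r$-path for $G$ is $(r,R,\Theta)$-lacunary.
\end{lemma}

\begin{proof}
In this proof $O(\cdot)$ hides a factor $L^C$, with $C$ independent of $C_2$. Let $x_0,\dots,x_q$ be a subpath which is an $r'$-loop. Drop $x_q$ and take the indices in $\mathbb Z/q$. By Lemma \ref{shadow}, $\|DG^j(x_t)\|\le2L^2$ for all $t$ and $0\le j\le q$. So that lemma applies to a full turn from any starting point. Put $\|p\|=\max_t\dist(x_t,x_{t+p})$. This function is subadditive, and
$$\|p\|=O(\dist(x_t,x_{t+p})+r')\quad\text{whenever }\dist(x_t,x_{t+p})=O(R).$$

If the conclusion fails, there are distances $\delta_1,\dots,\delta_{d+1}\le R$ between points of the loop with $\delta_1\ge\Theta r'$ and $\delta_{i+1}\ge\Theta\delta_i$. Let $p_i$ be the corresponding differences of indices. Let $\Gamma_j$ be the subgroup generated by $p_1,\dots,p_j$, with $\Gamma_0=\{0\}$. Then $\|p\|=O(\delta_j)$ for $p\in\Gamma_j$. In a chart at $x_0$, put $v_i=x_{p_i}-x_0$, so that $\delta_i=O(|v_i|)$. For $p\in\Gamma_{d+1}$, $0\le p<q$, put $A_p=DG^p(x_0)$. Lemma \ref{shadow} gives
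$$A_pv_i=x_{p+p_i}-x_p+O(R^\beta\delta_i+r').$$
Let $\Pi_j$ be the average of $A_p$ over $\Gamma_j$. If $i\le j$, the average of $x_{p+p_i}-x_p$ over $\Gamma_j$ is zero. If $i>j$, each of its terms is $v_i+O(\delta_i/\Theta)$. With $e_i=v_i/|v_i|$ we obtain
$$(\Pi_{j-1}-\Pi_j)e_i=\one_{i=j}\,e_i+O(\Theta^{-1}).$$
For large $C_2$ this makes $e_1,\dots,e_{d+1}$ linearly independent, which is impossible.
\end{proof}

Let $\mathrm{Par}(a,b)$ be the probability law on $[a,b]$ with density proportional to $t^{-11/10}$.

\begin{lemma}\label{heavy}
Let $\mu_0\ne0$ and $\mu_i=\mu_{i-1}+p_i(t_i)$ for $1\le i\le q$. Suppose that, given the past, $p_i$ is a fixed polynomial of degree at most $k$ with $p_i(0)=0$, and $t_i$ has law $\mathrm{Par}(a,b)$. If $q\le\frac12(b/a)^{1/10}$, then
$$\P(|\mu_q|\le\eta|\mu_0|)\le2\eta^{1/(2k)}\quad\text{for all }\eta>0.$$
\end{lemma}

\begin{proof}
The function $(|1-y|^{-1/2}-1)y^{-11/10}$ is positive on $(0,2)$, where its integral is less than $4$. It is negative for $y>2$, and its integral over $(5,\infty)$ is less than $-4$. So its integral over every half line $(y_0,\infty)$, $y_0\ge0$, is negative.

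Let $t$ have law $\mathrm{Par}(a,\infty)$. Since $|1-t/\zeta|\ge|1-t/|\zeta||$, it follows that $\E|1-t/\zeta|^{-1/2}\le1$ for all complex $\zeta\neq0$. Factoring and H\"older's inequality give $\E|p(t)|^{-1/(2k)}\le|p(0)|^{-1/(2k)}$ for every $p$ of degree at most $k$. Conditioning on $t\le b$ costs a factor $(1-(a/b)^{1/10})^{-1}$. Hence $\E|\mu_q|^{-1/(2k)}\le2|\mu_0|^{-1/(2k)}$, and Markov's inequality concludes.
\end{proof}

We measure the boundary of a set $A$ at scale $r$ by
$$E_r(A)=r^{-d}\iint_{\dist(x,y)\le r}|\one_A(x)-\one_A(y)|\,dm\,dm\le C.$$

\begin{lemma}\label{perimeter}
For $0<r\le r'\le\operatorname{diam}M$ we have $E_{r'}(A)\le C(r'/r)E_r(A)$. Consequently $E_r(A)\ge r\,m(A)(1-m(A))/C$, and a conservative bi-Lipschitz map changes $E_r(A)$ by a bounded factor.
\end{lemma}

\begin{proof}
In a convex chart, cut the segment from $x$ to $y$ into about $r'/r$ equal parts, use the triangle inequality and change variables. When $r'$ exceeds the size of the charts, pass through a finite chain of overlapping charts, using that $M$ is connected.
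\end{proof}

\section{A random perturbation}

Fix a conservative $C^\infty$ diffeomorphism $f$.

\subsection{Kicks}
Fix a finite atlas in which the volume, or the symplectic form, is constant. Let $\mathfrak g$ be the Lie algebra of trace free, or of Hamiltonian, $d\times d$ matrices. In both cases $\mathfrak gz=\R^d$ for $z\ne0$.

A \emph{level} of scale $r$ is a maximal $r$-separated subset of $M$. Its points are called \emph{cells}. For a cell $c$, translate one of the charts so that $c=0$. For $Y=(v,A)$ in the unit ball of $\R^d\oplus\mathfrak g$, let $V_{c,Y}$ be a conservative vector field, linear in $Y$, which equals $x\mapsto rv+Ax$ on $B(c,4r)$ and vanishes outside $B_c=B(c,Kr)$. Here $K\ge4$ is a constant. Such a field is obtained by cutting off a primitive, or a Hamiltonian, at scale $1$ and rescaling.

The \emph{variable} of $c$ is a pair $(Y_c,t_c)$. The vector $Y_c$ is uniform in the unit ball and independent of the small \emph{amplitude} $t_c$. The \emph{kick} $h_c$ is the time $t_c$ map of $V_{c,Y_c}$. It has the same law as its inverse. We divide each level into at most $C$ \emph{layers}, in each of which the balls $B_c$ are disjoint, and we apply the kicks layer by layer. For amplitude $t$ the following hold.

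\smallskip
\noindent(K1) A layer moves points by at most $Ctr$, and for $0\le\beta\le1$ it is within $Ctr^{-\beta}$ of the identity in $C^{1+\beta}$.

\noindent(K2) As functions of $t$, the quantities $h_c(x)$ and $h_c(x)-h_c(y)$ differ from their Taylor polynomials of degree $k$ by $O(t^{k+1}r)$ and $O(t^{k+1}\dist(x,y))$.

\noindent(K3) Let $x,x+z\in B(c,3r)$, $z\neq0$, and put $x'=h_c(x)$, $z'=h_c(x+z)-h_c(x)=e^{tA}z$. The density of $x'$ is at most $C(tr)^{-d}$. For a covector $\ell$, the densities of $\ell(x')$ and $\ell(z')$ are at most $C/(tr|\ell|)$ and $C/(t|z||\ell|)$. The density of $(x',z')$ is at least $(tr)^{-d}(t|z|)^{-d}/C$ on $B(x,tr/C)\times B(z,t|z|/C)$.

\smallskip
Indeed (K1) and (K2) follow by rescaling. For (K3), the map
$$Y\mapsto\Big(\frac{x'-x}{tr},\frac{z'-z}{t|z|}\Big)$$
is $O(t)$-close in $C^1$ to a uniformly surjective linear map.

\subsection{The perturbation}
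Let $B$ be a large integer depending only on $d$, and let $\e\to0$. All statements below are for small $\e$. Multiplicative constants may depend on $M$, $f$ and $B$. Put
$$n=\lceil\e^{-3}\rceil,\quad N=n^2,\quad\Lambda=\e^{-44},\quad\Lambda_1=\Lambda^{d+1},\quad L=\Lambda_1^{d+1},\quad\theta=L^{-3C_1},$$
$$\gamma=B^{-1/2},\quad s=\e^B,\quad S=s^{0.7},\quad T=\lceil s^{-5}\rceil,\quad\e_1=s^{2000d},\quad\rho=s^B.$$
We write $u\lle v$ if $u\le s^{-\delta}v$, where $\delta=CB^{-1/2}\log B$ and $C$ depends only on $d$. For example, $\e^{-C\log B}$, $s^{-C\gamma\log B}$ and $L^{C/\gamma}$ are all $\lle1$. This notation is used finitely many times, and we take $B$ so large that each such $\delta$ is less than $10^{-3}$.

There are three families of kicks.

\smallskip
\noindent\emph{Background.} For each dyadic $r$ between $\rho$ and a small constant, take a level of scale $r$ with amplitudes $\theta r^\gamma$. Let $F$ be $f$ followed by the background levels of scale larger than $s$, in decreasing order of scale. It is $C\theta$-close to $f$ in $C^1$, and it is $(L,\gamma)$-bounded.

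\noindent\emph{Stirring.} Let $\mathcal T=\{x:\|Df^t(x)\|\le\Lambda_1\text{ for }|t|\le n\}$. Let $O\supset\mathcal T$ be the union of the closed $\theta$-balls centered at a maximal $\theta$-separated subset of $\mathcal T$, and put
$$U=\bigcup_{|j|\le n}F^j(O).$$
Take a level of scale $s$. A cell within $Ks$ of $U$ is \emph{strong} and has amplitude $\e$. The other cells are \emph{weak}, and their amplitudes have law $\mathrm{Par}(\e^{41},\e)$.

\noindent\emph{Noise.} Take a level of scale $\rho$ with amplitudes of law $\mathrm{Par}(\e_1^2,\e_1)$. Let $\nu$ be the composition of its kicks.

\smallskip
All the variables are independent, except that $F$ decides which cells are strong. Let $g_0$ be $F$, followed by the stirring, followed by the remaining background levels in decreasing order of scale. The perturbation is
$$g=\nu\circ g_0.$$
It is smooth and conservative. By (K1), all partial compositions of the kicks are $2$-bi-Lipschitz, and for $\alpha<1/B$,
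\begin{equation}\label{close}
d_{C^{1+\alpha}}(g,f)\le C\big(\theta\log(1/\rho)+\e s^{-\alpha}+\e_1\rho^{-\alpha}\big)\to0.
\end{equation}

Most of the work concerns the stationary chain
$$X_t=\nu_t(g_0(X_{t-1})),\qquad t\in\mathbb Z,$$
where $X_0$ has law $m$ and the $\nu_t$ are independent copies of $\nu$. Let $\omega$ denote the background and stirring variables. Given $\omega$, the chain is Markov, with an operator $P$ whose kernel $p(x,y)$ is doubly stochastic. By (K3), $p\le\rho^{-2d}$. Paths of the chain are $s$-paths for $F$ and $C\theta$-paths for $f$.

\subsection{Cells which are met only once}
Step $t$ is the step from $X_{t-1}$ to $X_t$. It \emph{touches} a cell $c$ of scale $r$ if the orbit is in $B_c$ when $h_c$ is applied. From then on the step moves the point by less than $r$. Hence:

\smallskip
\noindent(T) If step $t$ touches $c$, then $X_t\in B(c,2Kr)$. If $X_t$ is within $r$ of $c$, then the orbit is in $B(c,2r)$ just before and just after $h_c$.

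\smallskip
A point is \emph{hot} if it is within $4Ks$ of $U$, and \emph{cold} otherwise. A step which ends within $s$ of a cold point touches no strong cell.

\begin{lemma}\label{resample}
Consider finitely many orbits, whose steps are divided into blocks. Let $\cS$ be a set of cells whose variables are independent of each other and of all the other data. Let $\Phi\ge0$ be a function of the orbits, including their positions between kicks, which vanishes unless each cell of $\cS$ is touched in at most one block. Then $\E\Phi$ does not change if each block is given its own independent copy of the variables of $\cS$.
\end{lemma}

\begin{proof}
Treat one cell $c$ at a time, conditioning on everything else. Changing its variable at a step which does not touch $c$ changes no position. So $\Phi$, restricted to the event that $c$ is touched in a given block and in no other, depends only on the value used in that block. On the event that $c$ is never touched, it depends on none of the values. Sum over these events.
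\end{proof}

\begin{lemma}\label{single}
Let $c$ be a background cell of scale $r$ whose variable is independent of all the other data. Let $\mathcal V_c$ be the event that $c$ is not touched before step $k$, and that the orbit is in $B(c,2r)$ when $h_c$ is applied in step $k$. Then $\mathcal V_c$ does not depend on the variable of $c$. Given the other data, and on $\mathcal V_c$, the law of any later position, restricted to the event that $c$ has not been touched again, has density at most $C(\theta r^{1+\gamma})^{-d}$. At most $C$ of the events $\mathcal V_c$ of one level occur together. The same holds for orbits read backwards.
\end{lemma}

\begin{proof}
On that event, delete $h_c$ from all the other steps. The later position is then the image of the kicked point under a volume preserving map which does not depend on the variable of $c$. Apply (K3). The multiplicity is bounded by (T).
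\end{proof}

\section{Close returns are rare}\label{sreturns}

\begin{proposition}\label{loops}
Let $16K\rho\le r<R$, with $R$ small. Let $x_t=G_t(x_{t-1})$, $1\le t\le q$, where $x_0$ has law $m$ and is independent of the maps $G_t$. Suppose that each $G_t$ is $f$ followed by kicks, and is $C$-bi-Lipschitz. Suppose that each $G_t$ includes the background levels of scales in $[r/16K,R]$, that these satisfy (T), and that their variables are independent of all the others. Then the probability that some subpath is both an $r$-loop and a concatenation of at most $b$ paths which are $(r,R,\Theta)$-lacunary is at most
$$q^2Q^{d+3+\log_2b}(r/R)^d,\qquad\text{where } Q=Cq^4\Big(\frac{\Theta}{\theta r^\gamma}\Big)^d\log\frac1r.$$
\end{proposition}

\begin{proof}
Let $r'\ge r$. For $0\le i\le d+1$, say that an $r'$-loop has \emph{rank $i$} if its distances in $(r',R]$ can be covered by $i$ bands. For $j\ge1$, say that it has rank $d+1+j$ if it is a concatenation of at most $2^j$ lacunary paths. A lacunary loop has rank $d+1$, and ranks pass to subloops. We show by induction on $i$ that a given time interval carries an $r'$-loop of rank $i$ with probability at most $Q^{i+1}(r'/R)^d$. This is trivial for $r'>R$.

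Pass to a minimal $r'$-subloop, on $[a,a']$. Then $x_{a+1},\dots,x_{a'}$ is $r'$-separated. If $i\le d+1$, put $k=a'$. Otherwise choose $k\in(a,a']$ so that each of $[a,k]$ and $[k,a']$ is a concatenation of at most $2^{j-1}$ lacunary paths. Let $x_t$ be the point nearest to $x_k$ with $t\in(a,a']\setminus\{k\}$, and let $\iota>r'$ be its distance to $x_k$. Fix $a,a',k,t$, at the cost of a factor $q^4$.

Suppose that $\iota\le R$, and fix a dyadic $u$ with $u<\iota\le2u$. There is a background cell $c$, of scale $r_c\in[u/8K,u/4K]$, within $r_c$ of $x_k$. By (T), the loop touches $c$ only at step $k$. Consider the subpath on $[t-1,k-1]$ if $t<k$, and on $[k,t]$ if $t>k$. It is a $C\Theta u$-loop of rank $i-1$. For $i\le d+1$ this is because the band containing $\iota$ is no longer needed.

If $t<k$, this shorter loop is determined by $x_a$ and by steps which do not touch $c$. Lemma \ref{single} bounds the conditional probability that $x_{a'}$ is within $r'$ of $x_a$ by $C(r'/\theta r^\gamma u)^d$. If $t>k$, read the orbit backwards from $x_{a'}$, which also has law $m$ and is independent of the maps. This gives the same bound. Summing over $c$, the probability in both cases is at most
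$$C\Big(\frac{r'}{\theta r^\gamma u}\Big)^dQ^i\Big(\frac{\Theta u}R\Big)^d.$$

If $\iota>R$, or if there is no index $t$, apply Lemma \ref{single} with $u=R$ to get the bound $C(r'/\theta r^\gamma R)^d$. This is the only case when $i=0$. Summing over $u$ and the indices completes the induction.
\end{proof}

The first application shows that the noise is not used twice.

\begin{proposition}\label{fresh}
With probability at least $1-s$, the path $X_0,\dots,X_T$ is $16K\rho$-separated.
\end{proposition}

\begin{proof}
By stationarity it suffices to show, for $1\le q\le T$, that the event $\mathcal R=\{\dist(X_0,X_q)\le16K\rho\}$ has probability at most $Cs^{20}$. Put $L'=\e_1^{-4}$ and $y_t=g_0^{t-q}(X_0)$. The map $g_0$ is $(L',\gamma)$-bounded.

Suppose first that $\|Dg_0^{q-t}(y_t)\|<L'$ for $1\le t\le q$. On $\mathcal R$, Lemma \ref{shadow}, applied backwards from $y_q=X_0$, shows that the path is $L'^{\,C}$-tame for $g_0$. By Lemma \ref{lacunary} it is lacunary, with $\Theta=s^{-C}$ and $R=s^{C\sqrt B}<s$. Proposition \ref{loops} bounds the probability of this case by $s^{dB-C\sqrt B}$.

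Otherwise, condition on $\omega$ and $X_0$, and let $k\ge1$ be the last time with $\|Dg_0^{q-k}(y_k)\|\ge L'$. Choose a unit covector $\ell_q$ such that the covectors $\ell_t=\ell_q\circ Dg_0^{q-t}(y_t)$ satisfy $|\ell_k|\ge L'$. For $k\le t\le q$ we have $|\ell_t|\le CL'$. On $\mathcal R$, Lemma \ref{shadow} keeps the orbit within $L'^{\,C}\rho$ of $y_t$ at these times. We stop the process if this fails.

Follow the number $\mu=\ell_t(x-y_t)$, where $x$ is the current position. Each application of $g_0$ changes $\mu$ by at most $L'^{\,C}\rho^{1+\gamma}$. By (K2), each noise kick adds a polynomial of degree $50d$ in its amplitude, without constant term, up to an error $CL'\rho\e_1^{50d}$. At most $CT$ cells are touched, so all these errors total less than $\rho$.

In step $k$, the noise cell nearest to the orbit gives a kick to which (K3) applies. After it, $|\mu|\ge\rho/\e_1$, except with probability $C\e_1$. On $\mathcal R$ the final value satisfies $|\mu|\le C\rho$. By Lemma \ref{heavy}, applied to $\mu$ with the errors removed, this has probability at most $C\e_1^{1/(100d)}=Cs^{20}$.
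\end{proof}

The second application is at the scale $S$. From now on, tame without further specification means $L$-tame for $f$. Put $s_1=L^{C_1+1}s$. The \emph{collar} is the closed $s_1$-neighborhood of $\partial O$. A time $\tau$ is a \emph{visit} if $\dist(X_\tau,O)\le s_1$.

\begin{lemma}\label{visits}
If $X_t$ is hot, there is a visit $\tau$ with $|\tau-t|\le n$. If $\tau$ is a visit, the path on $[\tau-n-1,\tau+n+1]$ is tame, and either $X_\tau$ is in the collar or $X_t\in U$ for $|t-\tau|\le n$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{shadow} to $f$ at points of $\mathcal T$, with $C\Lambda_1$ in place of $L$. It shows that a $C\theta$-path which is within $\theta$ of $O$ at time $0$ is $L$-tame on $[-n-1,n+1]$, both for $f$ and for $F$. Now apply the same lemma to $F$. If $X_t$ is within $4Ks$ of $F^j(y)$ with $y\in O$ and $|j|\le n$, then $X_{t-j}$ is within $s_1$ of $y$. If $\tau$ is a visit and $|t-\tau|\le n$, then $F^{\tau-t}(X_t)$ is within $s_1$ of $X_\tau$. So it lies in $O$, unless $X_\tau$ is in the collar.
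\end{proof}

\begin{definition}
A path is \emph{admissible} if it is a concatenation of at most $B^6$ tame paths, at most $1000$ of which contain a hot point. The path $X_0,\dots,X_N$ is \emph{regular} if each admissible subpath is $S$-separated and has at most one point in the collar.
\end{definition}

\begin{proposition}\label{regular}
The probability that $X_0,\dots,X_N$ is not regular is $\lle s^{1.3}$.
\end{proposition}

\begin{proof}
Take a minimal admissible subpath violating the definition. At the cost of a factor $N^C$, fix its time interval, say $[0,q]$, and the endpoints of the pieces containing hot points. Call these the hot pieces. By minimality $X_1,\dots,X_q$ is $S$-separated. Moreover, either the subpath is an $S$-loop, or both its endpoints are in the collar. Condition on the background. By Lemma \ref{resample}, we may draw the stirring anew at each step.

Proposition \ref{loops} does not yet apply, because the strong cells depend on $F$. We compare with a chain $X'$ which has the same background, in which all stirring cells are weak and are drawn anew at each step, and which makes an extra random jump at the end of each hot piece.

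Let $[a,a']$ be a hot piece. Its tameness gives $\|Df^j(X_a)\|\le L$ for $j\le a'-a$. By Lemma \ref{shadow}, both chains, when started from such a point, stay within $s_2=L^Cs$ of its $F$-orbit during the piece. Take for the jump a randomly chosen layer of scale $Cs_2$, with a small fixed amplitude. By (K3), the density of $X'_{a'}$ is at least $s_2^{-d}/C$ on the $s_2$-ball about $F^{a'-a}(X_a)$. The last stirring gives $X_{a'}$ a density at most $C(\e^{41}s)^{-d}$. Outside the hot pieces the two chains have the same transitions to cold points. Therefore, on the event considered, the joint law of the points of $X$ which are not interior to a hot piece is at most $\e^{-C}$ times the corresponding law for $X'$. The interior points of the two chains differ by at most $2s_2\ll S$.

It remains to bound two probabilities for $X'$, whose variables are all independent. The first is that of an $S$-loop made of at most $B^6$ pieces which are $L^C$-tame for $F$. By Lemma \ref{lacunary} and Proposition \ref{loops}, it is $\lle S^d\le s^{1.4}$.

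The second is the probability that $X'_0$ and $X'_q$ are in the collar, and $X'_q$ is at distance at least $S/2$ from $X'_1,\dots,X'_{q-1}$. The collar has volume $\lle s$. It fills a fraction at most $Cs_1/u$ of any ball of radius $u\in[s_1,\theta]$. Apply Lemma \ref{single} in the last step, at a scale comparable to $S/16K$. The point $X'_q$ then has density at most $Cu^{-d}$ in a ball of radius $Cu$, where $u=\theta S^{1+\gamma}$. So this probability is $\lle s\cdot s/S=s^{1.3}$.
\end{proof}

\section{The noise spreads to the stirring scale}\label{sspread}

Everything in this section holds for the chain read in either direction of time. Regularity is symmetric, and kicks have the same law as their inverses. In either direction, the kicks of one step act near one point of the path, a different point for each step, as described in (T). Nothing else about their order is used. We write the proofs in the forward direction.

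\begin{definition}
A \emph{good segment} is an $S$-separated path of one of two types.

\noindent\emph{Type I.} It is tame, has $n$ steps, and lies in $U$.

\noindent\emph{Type II.} All its points are cold, and it is a concatenation of $B^5$ tame pieces, each of which has at most $2n$ steps and is not $\Lambda_1$-tame.
\end{definition}

\begin{lemma}\label{segments}
A regular path has an initial part which contains $100$ good segments with disjoint sets of steps. This part is a concatenation of at most $300(B^5+1)$ tame pieces, at most $600$ of which contain a hot point.
\end{lemma}

\begin{proof}
A \emph{round}, starting at time $t$, goes as follows. Cut off successively the shortest pieces which are not $\Lambda_1$-tame. They are tame by Lemma \ref{shadow}. A $\Lambda_1$-tame path of $2n$ steps has its midpoint in $\mathcal T\subset U$. So either we complete $B^5$ pieces as required for type II, or we first reach a hot point, at a time $t_1\ge t$. In the second case let $\tau_1$ be the last visit in $[t_1-n,t_1+n]$, and finish the round with the tame piece $[t_1,\tau_1+n+1]$.

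A round has at most $B^5+1$ pieces, and at most two of them contain a hot point. Thus $300$ rounds form an admissible path of fewer than $N$ steps, which is $S$-separated by regularity.

Suppose that three consecutive rounds, the first starting at $t$, give no segment of type II. They give visits $\tau_1<\tau_2<\tau_3$. The choice of $\tau_1$ forces $\tau_2>t_1+n>t$. By regularity, $X_\tau$ is outside the collar for $\tau=\tau_2$ or $\tau=\tau_3$. By Lemma \ref{visits}, the path on $[\tau,\tau+n]$ is of type I.
\end{proof}

Given $\omega$, let $k_t(x,\cdot)$ be the density of $X_t$, for the chain started at $x$ and restricted to the event that $X_0,\dots,X_t$ is a good segment.

\begin{lemma}\label{Ltwo}
For all $F$, $x$ and $t\le N$, we have $\E\big(\|k_t(x,\cdot)\|_2^2\mid F\big)\lle s^{-d}$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ start at $x$, with the same $\omega$, independent noise at step $1$, and the same noise at steps $2,\dots,t-1$. Jensen's inequality, applied to this common noise, bounds the expectation by
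\begin{equation}\label{weight}
\E\big(\one_{\mathcal G}\;p(Y_{t-1},X_t)\big),
\end{equation}
where $\mathcal G$ is the event that $X_0,\dots,X_t$ and $Y_0,\dots,Y_{t-1},X_t$ are both good. The integrand vanishes unless $\dist(X_{t-1},Y_{t-1})\le C\rho$. Put $w_j=\dist(X_j,Y_j)$.

\smallskip
\noindent{\bf The orbits separate.} Suppose there is a first $k<t$ with $w_k>\e s$. Then $w_k\le C\e s$, and we may assume $k\le t-2$. Take a background cell $c$, of scale $r\in[\e s/8K,\e s/4K]$, within $r$ of $Y_k$. Both paths are $S$-separated. So $X$ does not touch $c$, and $Y$ touches it exactly once, before the last step. Hence $X$ and the kernel $p$ in \eqref{weight} may be computed with $h_c$ deleted. By Lemma \ref{single}, $Y_{t-1}$ has conditional density $\lle s^{-d}$. Since $\int p(y,X_t)\,dm(y)=1$, summing over $c$ and $k$ gives a contribution $\lle s^{-d}$.

\smallskip
As $p\le\rho^{-2d}$, it remains to show that the probability that $X$ is good and $w_j\le\e s$ for all $j<t$ is at most $\rho^{2d}$. On this event each stirring cell is touched at no more than one time. By Lemma \ref{resample} we may draw the stirring anew at each time, the same for both orbits. Condition on the background and on the common noise. The pair $(X_1,Y_1)$ has density at most $\rho^{-4d}$, and the later steps preserve $m\times m$.

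\smallskip
\noindent{\bf Type I.} Let $\mathcal A$ be the operator on densities on $M\times M$ obtained by averaging over the stirring. We claim that
\begin{equation}\label{gap}
\|\mathcal A\psi\|_2^2\le(1-\e^2/C)\|\psi\|_2^2
\end{equation}
if $\psi$ is supported on pairs $(x,y)$ with $\dist(x,U)\le s$ and $\dist(x,y)\le C\e s$. The other maps act unitarily. So \eqref{gap} bounds the probability by $\rho^{-2d}e^{-1/(C\e)}$, which is enough.

Let $\|\psi\|_2=1$. For some layer, at least $1/C$ of $\int\psi^2$ comes from pairs with $x$ within $s$ of a strong cell of that layer. Let $\psi'$ be the result of averaging over the earlier layers. These are contractions and move points by less than $s$. So either $\|\psi'\|_2^2\le1-1/C$ and we are done, or $\|\one_\Omega\psi'\|_2^2\ge1/C$. Here $\Omega$ is the set of pairs with $x$ within $2s$ of a strong cell of the chosen layer.

Let $h$ be the map of this layer, and $\chi=\E\,\psi'\circ(h\times h)$. The squared norm drops by $\E\|\psi'\circ(h\times h)-\chi\|_2^2$. In each cell use the coordinates $(x,z)$ with $z=y-x$, and put $\lambda=1+\e/C$. Compare both $\psi'(x,z)$ and $\psi'(x,\lambda z)$ with the values of $\chi$ on $B(x,\e s/C)\times B(z,\e|z|/C)$. By the lower bound in (K3), the drop is at least
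$$\frac1C\int_\Omega|\psi'(x,z)-\psi'(x,\lambda z)|^2\ge\frac1C(1-\lambda^{-d/2})^2\|\one_\Omega\psi'\|_2^2.$$
The last inequality holds because the dilation multiplies norms by $\lambda^{-d/2}$. This proves \eqref{gap}.

\smallskip
\noindent{\bf Type II.} The probability that $w_j\le\rho^7$ for some $1\le j<t$ is at most $CN\rho^{3d}$. We discard this event. We also stop the process if a strong cell is touched or the distance exceeds $\e s$.

Starting at time $1$, we make successive \emph{attempts}. For an attempt starting at time $u$, let $J$ be the first integer with $\|Df^J(X_u)\|\ge\Lambda$. The attempt ends in success as soon as $w_j\ge w_u/\e$, and otherwise it ends in failure at time $u+J$. By Lemma \ref{shadow}, the path on $[u,u+\min(J,4n)]$ is $\Lambda_1$-tame, so it contains no whole piece of a segment of type II. Such a segment therefore contains at least $B^5/2$ attempts, each with $J\le4n$.

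We claim that, given the past, such an attempt fails with probability at most $C\e^{1/(100d)}$. Choose covectors $\ell_j=\ell_J\circ Df^{J-j}(f^jX_u)$ with $|\ell_J|=1$ and $|\ell_0|\ge\Lambda$. They have norm at most $C\Lambda^d$. In charts along the $f$-orbit of $X_u$, follow the number $\mu=\ell_j(Y-X)$. Both orbits stay within $CL^{C_1}\theta$ of that orbit, and until success they are within $Cw_u/\e$ of each other. Hence $f$, the background and the common noise change $\mu$ by less than $w_u$ in total. By (K2), each stirring kick adds a polynomial of degree $50d$ in its amplitude, without constant term. The remainders total at most $Cn\Lambda^d\e^{50d}w_u\le w_u$.

By (K3), after the kick of the nearest stirring cell in the first step, we have $|\mu|\ge\e^{-2}w_u$ except with probability $C\e^{-2}/(\e^{41}\Lambda)=C\e$. A failure ends with $|\mu|\le Cw_u/\e$. At most $Cn\le\frac12\e^{-4}$ cells are touched, so Lemma \ref{heavy} proves the claim.

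Since $\rho^7=\e^{7B^2}$, there cannot be $7B^2$ successes in a row. So at least $B^3/20$ of the first $B^5/2$ attempts fail. This has probability at most $C\e^{B^3/(2000d)}\le\rho^{3d}$.
\end{proof}

One segment does not give a small enough exceptional set, which is why we use $100$ of them. Put $D=s^{-d-0.02}$. Given $\omega$, say that $x$ \emph{spreads} if the chain started at $x$ has an event $\mathcal E_x$ of probability at least $0.9$ such that

\noindent(a) the law of $X_N$ restricted to $\mathcal E_x$ has density at most $D$;

\noindent(b) on $\mathcal E_x$ we have $\dist(X_t,x)>s^{1.09}$ for $1\le t\le N$.

\begin{proposition}\label{spread}
With probability tending to $1$, the points which do not spread, forwards or backwards, form a set of volume at most $s^{1.27}$.
\end{proposition}

\begin{proof}
Put $D_0=s^{-d-0.015}$. Call a good segment on $[t,t']$ \emph{heavy} if $k_{t'-t}(X_t,X_{t'})>D_0$, and \emph{light} otherwise. We first bound the probability that the path is regular and the segments of Lemma \ref{segments} are all heavy.

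Fix their intervals $[t_i,t_i']$, at the cost of a factor $N^{200}$. Restrict to the event that these segments are good, and that the gaps before and between them consist of at most $400B^5$ tame pieces, at most $800$ of which contain a hot point. Given $\omega$ and the gaps, the interiors of the segments are independent. Draw a second copy of each interior from the same conditional law. Choosing one copy of each gives $2^{100}$ paths. They all have the restricted law of $X$, and they are all admissible on $[0,t'_{100}]$. Let $\mathcal H$ be the event that they are all $S$-separated on this interval. By Proposition \ref{regular}, its complement has probability $\lle s^{1.3}$.

The probability that $\mathcal H$ holds and all the segments are heavy is at most
$$D_0^{-100}\;\E\Big(\one_{\mathcal H}\prod_ik_{t_i'-t_i}(X_{t_i},X_{t_i'})\Big).$$
The $i$th factor cancels the normalization of the conditional law of the $i$th copy. That copy becomes a chain $Y$ started at $X_{t_i}$, with independent noise, restricted to be good, and weighted by $p(Y_{t_i'-1},X_{t_i'})$. Let each gap be a block, and let each segment together with its copy be a block. On $\mathcal H$, no cell of scale at most $s$ is touched in two blocks. Condition on $F$. By Lemma \ref{resample}, the blocks may be given independent variables for these cells. Now drop $\one_{\mathcal H}$ and integrate the blocks from the last to the first. Each segment contributes at most $\sup_x\E(\|k_{t_i'-t_i}(x,\cdot)\|_2^2\mid F)$. By Lemma \ref{Ltwo}, the bound is $\lle s^{1.5}$.

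Let $\mathcal E$ be the event that there is a light good segment on some $[t,t']\subset[0,N]$, with $X_0,\dots,X_{t'}$ being $S$-separated. We have shown that $\P(\mathcal E^c)\lle s^{1.3}$. By Markov's inequality, with probability tending to $1$, we have $\P(\mathcal E\mid\omega,X_0=x)\ge0.95$ outside a set of volume $\frac12s^{1.27}$.

Given $\omega$ and $x$, on the event that $[t,t']$ is light, $X_{t'}$ has density at most $D_0$. So does $X_u$ for $u\ge t'$, because $p$ is doubly stochastic. Since $N^2D_0\le D$, this gives (a). On $\mathcal E$, a return as in (b) can occur only after $t'$. Its probability is thus at most $CNDs^{1.09d}$, which tends to $0$. Removing these returns from $\mathcal E$ defines $\mathcal E_x$.
\end{proof}

\section{Almost invariant sets have small boundaries}\label{sboundary}

Let $\sigma$ be a dyadic number in $[s^{1.1},2s^{1.1}]$. Put $a=\theta\sigma^{1+\gamma}$, the size of the displacements caused by the background at scale $\sigma$. Thus $s^{1.1}\lle a$.

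\begin{proposition}\label{boundary}
With probability tending to $1$, $\omega$ has the following property. If $A_-,A,A_+$ are measurable sets such that, for both signs,
$$\P\big(\one_A(X_0)\ne\one_{A_\pm}(X_{\pm N})\mid\omega\big)\le s^2,$$
then $E_a(A)\le s^{0.03}\big(E_a(A_-)+E_a(A_+)\big)+s^{1.2}$.
\end{proposition}

\begin{proof}
Fix a background layer of scale $\sigma$, and write $g_0=\Phi^+\circ h\circ\Phi^-$, where $h$ is the map of this layer. We introduce two auxiliary random objects, independent of $\omega$. The first is a set $\cS$ which contains each cell of the layer independently with probability $\pi=1/(1000N)$. The second is a sample $Z$ of $\lceil s^{-d-0.03}\rceil$ independent points of law $m$.

Join two points of $Z$ if their distance is at most $s$. The resulting graph is connected, except with probability $s^{10}$. For a labeling $\xi:Z\to\{0,1\}$, let $\partial\xi$ be the number of edges whose ends have different labels. When the graph is connected, at most $2|Z|^{2j}$ labelings have $\partial\xi=j$.

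\smallskip
\noindent{\bf First step: decoding.} Given $z$, start at $\Phi^+(z)$, apply $\nu_1$ and then the steps $2,\dots,N$. Kill the chain if it touches a cell of $\cS$. Let $\kappa_z$ be the density of the final position. For a labeling $\xi_+$ and $i\in\{0,1\}$, form the score
$$\frac1{|Z|}\sum_{y\in Z,\ \xi_+(y)=i}\min(\kappa_z(y),D).$$
Put $v^+(z)=i$ if $i$ is the only label with score above $1/2$, and $v^+(z)=*$ if there is no such label. Define $v^-(z)$ from a labeling $\xi_-$ in the same way, running $N$ steps backwards from $(\Phi^-)^{-1}(z)$. Because of the killing, \emph{the functions $v^\pm$ do not depend on the variables of $\cS$.}

\smallskip
\noindent{\bf Second step: an inequality for all labelings.} Put
$$W=\sum_{c\in\cS}m\big\{z\in B_c:\{v^-(z),v^+(h_cz)\}=\{0,1\}\big\},$$
and let $\overline W$ be its mean over the variables of $\cS$. Given everything else, the terms are independent and bounded by $V=C\sigma^d$. Since $e^{-x}\le1-x/2$ on $[0,1]$, we get $\E e^{-W/V}\le e^{-\overline W/(2V)}$. Hence $\P(\overline W>2W+2Vu)\le e^{-u}$ for $u>0$. Summing over the labelings shows that, except with probability $2s^{10}$,
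\begin{equation}\label{all}
\overline W\le2W+C\sigma^d(1+\partial\xi_-+\partial\xi_+)\log(1/s)\quad\text{for all }\xi_-,\xi_+.
\end{equation}
So, with probability tending to $1$, $\omega$ satisfies Proposition \ref{spread} and, for each layer, \eqref{all} fails with conditional probability at most $s^5$. Fix such an $\omega$, and sets $A,A_\pm$ as in the statement. Take $\xi_\pm=\one_{A_\pm}|_Z$. We shall average \eqref{all} over $\cS$ and $Z$.

\smallskip
\noindent{\bf Third step: the decoding is accurate.} Put $u^-=\one_{\Phi^-A}$ and $u^+=\one_{h\Phi^-A}$. Call $z$ \emph{reliable} for the sign $+$ if $x=(h\Phi^-)^{-1}(z)$ spreads forwards and, for the chain started at $x$, the probability that $\one_{A_+}(X_N)\ne\one_A(x)$ is at most $0.1$. For the sign $-$ use $x=(\Phi^-)^{-1}(z)$ and the backward chain. For each sign the unreliable points have volume at most $2s^{1.27}$.

By Bernstein's inequality, a score differs from its mean by more than $0.1$ with probability at most $2e^{-|Z|/(CD)}\le s^{10}$. At a reliable point the score of the wrong label has mean at most $0.1$. So there $v^\pm(z)\in\{u^\pm(z),*\}$, except with probability $s^{10}$. As $u^-=u^+\circ h$, it follows that
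\begin{equation}\label{upper}
\E W\le Cs^{1.27}.
\end{equation}

Now let $z\in B_c$ be reliable, and condition on $c\in\cS$. On $\mathcal E_x$ the chain does not touch $c$ again. Indeed, by (T) this would give $\dist(X_t,x)\le C\sigma$ for some $1\le|t|\le N$, contrary to (b). Each step touches at most one other cell of the layer. So the killed part of $\mathcal E_x$ has expected mass at most $N\pi$, and it has mass at most $0.1$ with probability at least $0.99$. In that case (a) shows that the score of the correct label has mean at least $0.7$. Thus $v^\pm(z)=u^\pm(z)$ with conditional probability at least $0.98$.

Let $h'_c$ be independent copies of the kicks, and put
$$\Delta=\sum_c\E\,m\{z\in B_c:u^-(z)\ne u^+(h_c'z)\},$$
the sum being over the whole layer. The last paragraph, applied to $z$ and to $h_c'z$, gives
\begin{equation}\label{lower}
\E\overline W\ge\tfrac\pi2\big(\Delta-4s^{1.27}\big).
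\end{equation}

\smallskip
\noindent{\bf Fourth step: the conclusion.} Take a further copy $h_c''$. By the triangle inequality and (K3), the term of $c$ in $\Delta$ is at least
$$\frac12\,\E\int|u^-\circ h_c'^{-1}-u^-\circ h_c''^{-1}|\,dm\ge\frac{a^{-d}}C\iint_{\substack{x\in B(c,2\sigma)\\ \dist(x,y)\le a/C}}|u^-(x)-u^-(y)|.$$
The maps $\Phi^-$ of the different layers of scale $\sigma$ differ by $2$-bi-Lipschitz maps which move points by less than $\sigma$. Every point is within $\sigma$ of a cell of some layer. By Lemma \ref{perimeter}, some layer therefore has $\Delta\ge E_a(A)/C$. We use this layer.

Finally, $\E\,\partial\xi_\pm\le|Z|^2s^dE_s(A_\pm)\le C|Z|^2s^d(s/a)E_a(A_\pm)$, and
$$\sigma^d|Z|^2s^d(s/a)\lle s^{0.1(d-1)-0.06}\le s^{0.04},$$
because $d\ge2$. Since $\overline W\le1$, combining \eqref{all}, \eqref{upper} and \eqref{lower} gives
$$E_a(A)\lle s^{0.04}\big(E_a(A_-)+E_a(A_+)\big)+s^{1.27},$$
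which proves the proposition.
\end{proof}

\section{Typical maps are weakly mixing}

\begin{proposition}\label{correlation}
If $\varphi:M\to\mathbb C$ is continuous and $\int\varphi\,dm=0$, then $\E|\langle\varphi\circ g^T,\varphi\rangle|^2\to0$ as $\e\to0$.
\end{proposition}

\begin{proof}
We first show that $\|P^T\varphi\|_2\to0$ in probability. For this we may assume that $\varphi$ is real and $|\varphi|\le1$. Fix $\eta>0$. Let $\omega$ be as in Proposition \ref{boundary}, and suppose that $\|P^T\varphi\|_2\ge\eta$.

The numbers $\|P^t\varphi\|_2^2$ are non-increasing. So they drop by at most $200N/T$ on some interval $[t,t+100N]\subset[0,T]$. Put $\varphi_i=P^{t+(50-i)N}\varphi$ for $|i|\le50$. Then $\varphi_i(X_{iN})$ is a martingale whose increments have variance at most $200N/T$. Averaging over $y\in(0,\eta^2/4)$, we find a $y$ such that the sets $A_i=\{\varphi_i>y\}$ satisfy
$$\sum_i\P\big(\one_{A_i}(X_{iN})\ne\one_{A_{i+1}}(X_{(i+1)N})\mid\omega\big)\le C\eta^{-2}\sqrt{N/T}\le s^2.$$
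Fifty applications of Proposition \ref{boundary} give $E_a(A_0)\le Cs^{1.2}$.

On the other hand, the positive and negative parts of $\varphi_0$ each have integral at least $\eta^2/2$. So $A_0$ and its complement have volume at least $\eta^2/4$. Lemma \ref{perimeter} gives $E_a(A_0)\ge\eta^4a/C$. Since $s^{1.1}\lle a$, this is a contradiction for small $\e$.

Now let $x,x'$ be independent points of law $m$. Then
$$\E|\langle\varphi\circ g^T,\varphi\rangle|^2=\E\big(\varphi(g^Tx)\,\overline{\varphi(x)}\;\overline{\varphi(g^Tx')}\,\varphi(x')\big).$$
If every step of each of the two orbits is given independent noise, the right side becomes $\E|\langle P^T\varphi,\varphi\rangle|^2$, which tends to $0$. By Lemma \ref{resample} and (T), the two models agree on the event that the $2T$ points reached are at mutual distances greater than $4K\rho$. Points of different orbits are independent, with law $m$. So, by Proposition \ref{fresh}, this event has probability at least $1-2s-CT^2\rho^d$, which tends to $1$.
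\end{proof}

\begin{theorem}\label{main}
Let $\alpha_0=1/B$, which depends only on $d$. For $0\le\alpha<\alpha_0$, a typical map in $\D^\alpha$ is weakly mixing.
\end{theorem}

\begin{proof}
Let $(\varphi_j)$ be a sequence of continuous functions of mean zero which is dense among the functions of mean zero in $L^2(m)$. The sets
$$\mathcal U_j=\{G\in\D^\alpha:\ |\langle\varphi_j\circ G^t,\varphi_j\rangle|<1/4\text{ for some }t\ge1\}$$
are open. By \eqref{close} and Proposition \ref{correlation}, their closures contain every smooth conservative $f$. So they are dense.

If $G$ is not weakly mixing, it has an eigenfunction $\psi$ of mean zero and norm one. Choose $j$ with $\|\varphi_j-\psi\|_2<1/4$. Then $|\langle\varphi_j\circ G^t,\varphi_j\rangle|>1/4$ for all $t$, so $G\notin\mathcal U_j$. Thus every map in $\bigcap_j\mathcal U_j$ is weakly mixing.
\end{proof}

In the symplectic setting the kicks are Hamiltonian. Hence the same proof applies in the closure of the smooth Hamiltonian diffeomorphisms.

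\begin{corollary}\label{pseudo}
Let $0\le\alpha<\alpha_0$. For a typical map in $\D^\alpha$, we have $p\omega(x)=\{m\}$ for almost every $x$, and $m$ is the only pseudo-physical measure.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{main} and Birkhoff's theorem. Any other measure has a neighborhood which does not contain $m$.
\end{proof}

\begin{corollary}\label{Cone}
Weak mixing holds on a dense $G_\delta$ subset of the space of all conservative $C^1$ diffeomorphisms of $M$.
\end{corollary}

\begin{proof}
The smooth conservative diffeomorphisms are $C^1$ dense in this space. This is due to Avila \cite{A} in the volume preserving setting and to Zehnder \cite{Z} in the symplectic setting. So the space is $\D^0$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
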